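\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}

\newtheorem*{namedtheorem}{\theoremname}
\newcommand{\theoremname}{}
\newenvironment{named}[1]{\renewcommand{\theoremname}{#1}\begin{namedtheorem}}{\end{namedtheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\IA}{\mathrm{IA}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SAut}{SAut}
\DeclareMathOperator{\Inn}{Inn}

\begin{document}

\title[Finite-index subgroups of $\IA_n$]{On the abelian and solvable quotients of finite-index subgroups of $\IA_n$}
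\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the finite-index subgroups of the Torelli group $\IA_n<\Aut(F_n)$, for $n\ge 4$. First, we show that all of them have the same first Betti number, which settles a question of Ershov and He in the case of free groups. We then prove that their virtually solvable quotients are finite-by-nilpotent. As a consequence, every term of the Johnson filtration of $\Aut(F_n)$, however deep, has finitely generated abelianization. The main tool is an averaged form of the crossed lantern relation used by Aramayona and Mart\'inez-P\'erez.
\end{abstract}

\maketitle

\section{Introduction}

Let $F_n$ be the free group of rank $n$. The {\em Torelli group} $\IA_n$ is the kernel of the natural map $\Aut(F_n)\to\GL(n,\Z)$. It is finitely generated \cite{Magnus}, and its abelianization is free abelian of rank $n^2(n-1)/2$; see \cite[Theorem 6.1]{Kawazumi}.

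The group $\IA_n$ is residually finite and contains non-abelian free groups, so one might expect new abelian quotients to appear on passing to subgroups of finite index. In this paper we show that, up to torsion, this does not happen once $n\ge4$, and that the same is true of solvable quotients.

\subsection{First Betti number}
Our starting point is the following problem, which is the free group case of Question 1.8 of Ershov--He \cite{EH}.

\begin{problem}\label{qn}
Does every finite-index subgroup of $\IA_n$ have the same first Betti number as $\IA_n$?
\end{problem}

The answer is negative for $n=2$, since $\IA_2\cong F_2$, and for $n=3$ by \cite{EH}. Ershov and He expected their question to have a negative answer. We will prove:

\begin{theorem}\label{thma}
Let $n\ge4$, and let $\Gamma<\IA_n$ be a subgroup of finite index. Then the inclusion induces an isomorphism $H_1(\Gamma,\Q)\cong H_1(\IA_n,\Q)$. In particular, $b_1(\Gamma)=n^2(n-1)/2$.
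\end{theorem}

Denote by $\gamma_k\IA_n$ the $k$-th term of the lower central series. To our knowledge, the best previous result is Theorem 1.9 of \cite{EH}, which gives the conclusion when $\Gamma$ contains $\gamma_k\IA_n$ and either $k=2$ or $n\ge 8k-4$. It thus concerns finite quotients of $\IA_n$ that are nilpotent, of class small compared with $n$. The question in \cite{EH} is also asked for Torelli groups of surfaces, where Putman \cite{Putman2} had dealt with subgroups containing the Johnson kernel; we do not consider surfaces here.

\begin{remark}
As observed in \cite{EH}, a positive answer to Problem \ref{qn} forces every finite-index subgroup of $\Aut(F_n)$ to have finite abelianization. For $n\ge4$ this is now known, thanks to the computer-assisted proofs of Kazhdan's property (T) in \cite{KNO,KKN,Nitsche}. We use that fact once, at the end of section \ref{s:thma}.
\end{remark}

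\subsection{Solvable quotients}
Ershov and He also proved that every metabelian quotient of $\IA_n$ is nilpotent if $n\ge4$. With Theorem \ref{thma} in hand, we are able to treat quotients of arbitrary derived length. Recall that a group is {\em finite-by-nilpotent} if it has a finite normal subgroup with nilpotent quotient.

\begin{theorem}\label{thmb}
Let $n\ge4$, and let $\Gamma<\IA_n$ be a subgroup of finite index. Then every virtually solvable quotient of $\Gamma$ is finite-by-nilpotent.
\end{theorem}

The $k$-th term $\IA_n(k)$ of the {\em Johnson filtration} is the kernel of the action of $\Aut(F_n)$ on $F_n/\gamma_{k+1}F_n$; it contains $\gamma_k\IA_n$. We obtain:

\begin{corollary}\label{cor}
Let $n\ge4$. If a subgroup $K<\IA_n$ contains some term of the derived series of a finite-index subgroup of $\IA_n$, then $K$ has finitely generated abelianization. This applies to $\IA_n(k)$, to $\gamma_k\IA_n$, and to the $k$-th derived subgroup of $\IA_n$, for every $k$.
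\end{corollary}

Papadima--Suciu \cite{PS} showed that $b_1(\IA_n(2))$ is finite for $n\ge5$. Ershov--He \cite{EH} proved that $\gamma_k\IA_n$ and $\IA_n(k)$ have finitely generated abelianization if $k=2$ and $n\ge 4$, or if $n\ge8k-4$. Church--Ershov--Putman \cite{CEP} then proved that these groups are themselves finitely generated, provided $n$ exceeds a linear function of $k$. For a fixed $n$, those results cover finitely many terms of each filtration, whereas Corollary \ref{cor} covers all of them. We do not know whether all the terms are finitely generated.

\subsection{Crossed lanterns}
The idea behind Theorem \ref{thma} comes from work of Aramayona--Mart\'inez-P\'erez \cite{AM}. For a class of right-angled Artin groups, they proved that finite-index subgroups of the automorphism group that {\em contain} the Torelli group have finite abelianization; the case of $F_n$ is due to Bogopolski--Vikentiev \cite{BV}. Their key relation \cite[Lemma 3.6]{AM}, modelled on Putman's {\em crossed lantern relation} \cite{Putman1}, has the form
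\begin{equation}\label{eq:lantern}
t^k\,y\,t^{-k}=y\,x^k,
\end{equation}
where $t$ is a transvection and $x,y$ are partial conjugations. In a subgroup containing $y$ and $t^k$, it makes $x^k$ a commutator.

A finite-index subgroup $\Gamma<\IA_n$ need not contain $y$. Nevertheless, (\ref{eq:lantern}) survives in $H_1(\Gamma,\Q)$ after averaging over the powers of $y$. Applying it twice, with the roles of $x$ and $y$ exchanged, we find that a coroot of $\mathfrak{sl}_n$ acts on the class of $x$ as a product of two orthogonal projections. This is restrictive enough to show that $\IA_n$ fixes the relevant part of the class of $x$. A second use of (\ref{eq:lantern}), closer to the original one, shows that the partial conjugations account for all the remaining homology on which $\mathfrak{sl}_n$ acts non-trivially.

\subsection{Further applications}
We record three other consequences, again for $n\ge 4$.

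\smallskip
\noindent{\em A. Malcev completions.} The inclusion of a finite-index subgroup into $\IA_n$ induces an isomorphism of Malcev completions; see Lemma \ref{malcev}.

\smallskip
\noindent{\em B. Outer automorphisms.} Theorems \ref{thma} and \ref{thmb} also hold for $\IA_n/\Inn(F_n)$, with the appropriate value of $b_1$. This is clear for the latter. For the former, a homomorphism to $\Q$ from a finite-index subgroup of the quotient lifts to the preimage in $\IA_n$, extends to $\IA_n$, and still vanishes on $\Inn(F_n)$.

\smallskip
\noindent{\em C. Linear representations.} Suppose that a complex representation of a finite-index subgroup $A<\Aut(F_n)$ has virtually solvable image on $A\cap \IA_n$. Then it agrees, on a subgroup of finite index, with a representation of a subgroup containing the whole of $\IA_n$; see Proposition \ref{reps}.

\medskip
Section \ref{s:defs} fixes notation and states the results that we quote. Theorem \ref{thma} is proved in section \ref{s:thma}, and Theorem \ref{thmb} and its consequences in section \ref{s:solv}.

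\section{Definitions}\label{s:defs}

Throughout, $n\ge4$. Automorphisms are composed as maps, and $[a,b]=a^{-1}b^{-1}ab$.

\subsection{Automorphisms of free groups}
Fix a basis $a_1,\dots,a_n$ of $F_n$, and let $F^{(i)}$ be the subgroup generated by the $a_j$ with $j\ne i$. For $w\in F^{(i)}$, we consider the following automorphisms, each of which is the identity on $F^{(i)}$:
\[
\rho_{i,w}:a_i\mapsto a_iw,\qquad \lambda_{i,w}:a_i\mapsto w^{-1}a_i,\qquad \alpha_{i,w}:a_i\mapsto w^{-1}a_iw.
\]
When $w=a_j$ we write $\rho_{ij}$, $\lambda_{ij}$ and $\alpha_{ij}$. The first two are {\em transvections}, and the third is a {\em partial conjugation}. The following relations are immediate:
\begin{enumerate}
\item[(R1)] Each of $\rho_{i,w}$, $\lambda_{i,w}$, $\alpha_{i,w}$ is a homomorphism in $w$. Every $\rho_{i,w}$ commutes with every $\lambda_{i,w'}$, and $\alpha_{i,w}=\lambda_{i,w}\rho_{i,w}$.
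\item[(R2)] If $g\in\Aut(F_n)$ fixes $a_i$ and preserves $F^{(i)}$, then $g\rho_{i,w}g^{-1}=\rho_{i,g(w)}$ and $g\alpha_{i,w}g^{-1}=\alpha_{i,g(w)}$.
\end{enumerate}

Let $G=\SAut(F_n)$ be the preimage of $\SL(n,\Z)$ in $\Aut(F_n)$, and let $p:G\to\SL(n,\Z)$ be the projection. The group $G$ is generated by the $\rho_{ij}$ and $\lambda_{ij}$; see \cite{Gersten}.

\subsection{Torelli group}
For distinct $i,j,k$, set $\mu_{ijk}=\rho_{i,[a_j,a_k]}$.

\begin{theorem}[\cite{Magnus}]\label{magnus}
The group $\IA_n$ is generated by the $\alpha_{ij}$ and the $\mu_{ijk}$.
\end{theorem}

By (R2) we have $\mu_{ijk}=\rho_{ij}^{-1}\alpha_{jk}\rho_{ij}\alpha_{jk}^{-1}$, and so the $\alpha_{ij}$ normally generate $\IA_n$ in $G$. Since $\IA_n$ is finitely generated, each of its finite-index subgroups contains a further one which is normal in $G$.

\subsection{Crossed lanterns}
Let $\g=\mathfrak{sl}_n(\Q)$, and let $e_i\in\Q^n$ be the class of $a_i$. For $i\neq j$, let $X_{ij}\in\g$ send $e_i$ to $e_j$ and the other basis vectors to $0$, so that
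\[
p(\rho_{ij})=p(\lambda_{ij}^{-1})=1+X_{ij}.
\]
Put $h_{ij}=[X_{ij},X_{ji}]$, the Lie bracket. This is the diagonal matrix with entries $1$ at $e_j$, $-1$ at $e_i$, and $0$ elsewhere. Thus $(X_{ij},h_{ij},X_{ji})$ is an $\mathfrak{sl}_2$-triple, and $h_{ij}+h_{jk}=h_{ik}$.

\begin{definition}
A {\em crossed lantern of type $(i,j)$} is a quadruple $(x,y,t,u)$, with $x,y\in\IA_n$ and $t,u\in G$, such that $p(t)=1+X_{ij}$, $p(u)=1+X_{ji}$, and
\[
txt^{-1}=x,\qquad tyt^{-1}=yx,\qquad uyu^{-1}=y,\qquad uxu^{-1}=xy.
\]
\end{definition}

In a crossed lantern, (\ref{eq:lantern}) holds for every $k$. We will need two families of examples, the first of which is essentially the one in \cite[Lemma 3.6]{AM}.

\begin{lemma}\label{lanterns}
Let $i,j,k$ be distinct. Then:
\begin{itemize}
\item[i)] $(\alpha_{ij},\alpha_{ji},\lambda_{ij}^{-1},\lambda_{ji}^{-1})$ is a crossed lantern of type $(i,j)$;
\item[ii)] $(\alpha_{ij},\alpha_{ik},\rho_{kj},\rho_{jk})$ is a crossed lantern of type $(k,j)$.
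\end{itemize}
\end{lemma}

\begin{proof}
For i) we may work in $\Aut(\langle a_i,a_j\rangle)$. Write $c_w$ for the inner automorphism $z\mapsto w^{-1}zw$, so that $c_{ww'}=c_{w'}c_w$ and $gc_wg^{-1}=c_{g(w)}$. Then $x=c_{a_j}$ and $y=c_{a_i}$. As $t$ fixes $a_j$ and sends $a_i$ to $a_ja_i$, we get $txt^{-1}=x$ and $tyt^{-1}=yx$. The relations involving $u$ are symmetric. Part ii) follows from (R1) and (R2).
\end{proof}

\subsection{Finite-index subgroups of $\SL(n,\Z)$ and $\Aut(F_n)$}
The proof of Theorem \ref{thma} relies on the next three results.

\begin{theorem}[{\cite[\S16]{BMS}}]\label{super}
Let $\Lambda<\SL(n,\Z)$ have finite index. Every representation of $\Lambda$ on a finite-dimensional $\Q$-vector space agrees, on a subgroup of finite index, with a representation of the algebraic $\Q$-group $\SL_n$.
\end{theorem}

\begin{theorem}[\cite{LS}]\label{borel}
If $n\ge4$ and $\Lambda<\SL(n,\Z)$ has finite index, then $H_2(\Lambda,\Q)=0$.
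\end{theorem}

For large $n$ this is due to Borel \cite{Borel}. Li--Sun \cite{LS} showed that Borel's computation is valid in all degrees at most $n-2$; see also \cite{BaS}.

\begin{theorem}[\cite{KNO,KKN,Nitsche}]\label{T}
For $n\ge4$ the group $\Aut(F_n)$ has property (T). In particular, $H_1(A,\Q)=0$ for every finite-index subgroup $A<\Aut(F_n)$.
\end{theorem}

\section{Proof of Theorem \ref{thma}}\label{s:thma}

In this section $\Gamma<\IA_n$ denotes a finite-index subgroup which is normal in $G$. Let $M=H_1(\Gamma,\Q)$, a finite-dimensional vector space, and let $\kappa:G\to\GL(M)$ be the action induced by conjugation. We begin with a standard consequence of superrigidity, which separates $\kappa$ into an algebraic part and a finite part.

\begin{lemma}\label{split}
There are an algebraic representation $r:\SL_n\to\GL(M)$ and a representation $\omega:G\to\GL(M)$ with finite image, commuting with $r$, such that $\kappa(g)=r(p(g))\,\omega(g)$ for all $g\in G$.
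\end{lemma}

\begin{proof}
The group $\kappa(\IA_n)$ is finite, because $\Gamma$ acts trivially on $M$. The group $\kappa(G)$ is finitely generated and linear, hence residually finite. So there is a finite-index normal subgroup $A<G$ with $\kappa(A\cap\IA_n)=1$, and $\kappa|_A$ factors through $p(A)$. By Theorem \ref{super}, after shrinking $A$ we have $\kappa=r\circ p$ on $A$ for some algebraic representation $r$.

Define $\omega(g)=r(p(g))^{-1}\kappa(g)$. For $g\in G$ and $a\in A$,
\[
\kappa(g)\,r(p(a))\,\kappa(g)^{-1}=\kappa(gag^{-1})=r(p(g))\,r(p(a))\,r(p(g))^{-1}.
\]
Hence $\omega(g)$ commutes with $r(p(A))$, and by Zariski density with all of $r(\SL_n)$. It follows that $\omega$ is a homomorphism, and it is trivial on $A$.
\end{proof}

We regard $M$ as a $\g$-module by means of $r$, and write
\[
M=M_0\oplus M_+,
\]
where $M_0$ is the space of $\g$-invariants and $M_+=\g M$. Both summands are preserved by $\kappa$ and $\omega$. No quotient $\g$-module of $M_+$ has a non-zero invariant vector, by complete reducibility. Most of this section is devoted to the following statement.

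\begin{proposition}\label{main}
The group $\IA_n$ acts trivially on $M_+$.
\end{proposition}

Fix a positive definite inner product on $M$ which is invariant under the finite group $\omega(G)$. For $x\in\IA_n$ we have $\kappa(x)=\omega(x)$, and we let $P_x$ be the average of the elements of the finite cyclic group generated by $\omega(x)$. Thus $P_x$ is an orthogonal projection, and it commutes with $\g$.

Fix also an integer $N\geq 1$ divisible by the orders of $\IA_n/\Gamma$ and $\omega(G)$. For $x\in\IA_n$, let $v(x)\in M_+$ be the $M_+$-component of $\frac1N[x^N]$, where $[\,\cdot\,]$ denotes the class in $M$ of an element of $\Gamma$. Note that the restriction of $v$ to $\Gamma$ is a homomorphism whose image spans $M_+$.

\begin{lemma}\label{rules}
Let $x,y\in\IA_n$, $\gamma\in\Gamma$ and $g\in G$.
\begin{itemize}
\item[i)] $v(gxg^{-1})=\kappa(g)v(x)$. If $x$ and $y$ commute, then $v(xy)=v(x)+v(y)$.
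\item[ii)] $v(y\gamma)=v(y)+P_yv(\gamma)$.
\item[iii)] Suppose $t\in G$ satisfies $p(t)=1+X_{ij}$ and commutes with $x$. Then $X_{ij}v(x)=0$. If moreover $tyt^{-1}=yx$, then $X_{ij}v(y)=P_yv(x)$.
\end{itemize}
\end{lemma}

\begin{proof}
Part i) is clear, and ii) follows from the identity
\[
(y\gamma)^N=(y\gamma y^{-1})(y^2\gamma y^{-2})\cdots(y^N\gamma y^{-N})\,y^N,
\]
all of whose factors lie in $\Gamma$. For iii), let $k$ be a multiple of $N$. Then $\kappa(t^k)$ acts as $\exp(kX_{ij})$, and $x^k\in\Gamma$. By i), ii) and (\ref{eq:lantern}),
\[
\exp(kX_{ij})\,v(x)=v(x),\qquad \exp(kX_{ij})\,v(y)=v(yx^k)=v(y)+kP_yv(x).
\]
These are identities between polynomials in $k$, and we compare linear terms.
\end{proof}

The next lemma is the averaged form of the crossed lantern relation.

\begin{lemma}\label{averaged}
Let $(x,y,t,u)$ be a crossed lantern of type $(i,j)$.
\begin{itemize}
\item[i)] The vector $v_0=v(x)-h_{ij}v(x)$ is annihilated by $X_{ij}$, by $X_{ji}$, and by every element of $\g$ that annihilates $v(x)$.
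\item[ii)] If $v_0=0$, then $v(x)=X_{ij}v(y)$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $e=X_{ij}$, $f=X_{ji}$ and $h=h_{ij}$. Applying Lemma \ref{rules} iii) to $t$ and to $u$ gives
\[
e\,v(x)=0,\qquad e\,v(y)=P_yv(x),\qquad f\,v(y)=0,\qquad f\,v(x)=P_xv(y).
\]
Since the projections commute with $\g$, we obtain $f^2v(x)=0$ and
\begin{equation}\label{eq:h}
h\,v(x)=ef\,v(x)=P_xP_y\,v(x).
\end{equation}
Each $h$-eigencomponent of $v(x)$ is annihilated by $e$ and by $f^2$. By the representation theory of $\mathfrak{sl}_2$, only the eigenvalues $0$ and $1$ occur, and the component of eigenvalue $0$ is annihilated by $e$ and $f$. That component is $v_0$. By (\ref{eq:h}) we also have $v_0=(1-P_xP_y)v(x)$, and $1-P_xP_y$ commutes with $\g$. This proves i).

If $v_0=0$, then $\|v(x)\|=\|P_xP_yv(x)\|\le\|P_yv(x)\|$. As $P_y$ is an orthogonal projection, this forces $P_yv(x)=v(x)$, that is, $e\,v(y)=v(x)$.
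\end{proof}

We now determine the weight of the class of a partial conjugation.

\begin{lemma}\label{weight}
For all $i\neq j$ and $k\ne j$, we have $h_{kj}\,v(\alpha_{ij})=v(\alpha_{ij})$.
\end{lemma}

\begin{proof}
After relabelling, we may take $(i,j)=(1,2)$. Write $v=v(\alpha_{12})$. The element $\alpha_{12}$ commutes with $\rho_{k2}$ for $k\ne2$, and with $\rho_{kl}$ for $k,l\ge3$. By Lemma \ref{rules} iii), $v$ is annihilated by
\begin{equation}\label{eq:ann}
X_{k2}\quad(k\ne2),\qquad X_{kl}\ \text{ and }\ h_{kl}\quad(k,l\ge3,\ k\neq l).
\end{equation}

We claim that $h_{13}v=0$ also. Let $v'=v(\alpha_{42})$. The elements $\alpha_{12}$ and $\alpha_{42}$ commute, and their product commutes with $\rho_{14}$ and $\rho_{41}$. Hence $h_{14}(v+v')=0$. Moreover $\alpha_{42}$ commutes with $\rho_{13}$ and $\rho_{31}$, so $h_{13}v'=0$. As $h_{13}$ and $h_{14}$ commute, we deduce that $h_{13}h_{14}v=0$. But $h_{14}v=h_{13}v$, since $h_{34}v=0$. Thus $h_{13}^2v=0$, and the claim follows because $h_{13}$ is diagonalizable.

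Now apply Lemma \ref{averaged} i) to the crossed lantern in Lemma \ref{lanterns} i). The vector $v_0=v-h_{12}v$ is annihilated by $X_{21}$, by $h_{13}$ and by the elements in (\ref{eq:ann}). The Lie algebra these generate contains $h_{12}$, and so contains all the diagonal matrices in $\g$. It also contains $X_{k1}=[X_{21},X_{k2}]$ for $k\ge3$, and therefore every $X_{ab}$ such that $a$ precedes $b$ in the order $3,4,\dots,n,1,2$. Hence $v_0$ is annihilated by a Borel subalgebra, and so it is $\g$-invariant. Since $v_0\in M_+$, we get $v_0=0$, that is, $h_{12}v=v$. Finally, for $k\ge3$ we have $h_{1k}v=0$, and hence $h_{k2}v=h_{12}v=v$.
\end{proof}

Let $U\subset M_+$ be the $\g$-submodule generated by all the vectors $v(\alpha_{ij})$.

\begin{lemma}\label{U}
The subspace $U$ is $G$-invariant, and $\IA_n$ acts trivially on it.
\end{lemma}

\begin{proof}
By Lemma \ref{weight}, Lemma \ref{averaged} ii) applies to both families in Lemma \ref{lanterns}. It gives
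\[
v(\alpha_{ij})=X_{ij}\,v(\alpha_{ji})=X_{kj}\,v(\alpha_{ik})
\]
for all distinct $i,j,k$. Any two ordered pairs of distinct indices are related by a sequence of moves $(i,j)\mapsto(j,i)$ and $(i,j)\mapsto(i,k)$. Therefore each single vector $v(\alpha_{ij})$ generates $U$ as a $\g$-module.

The transvections $\rho_{ij}$ and $\lambda_{ij}$ commute with $\alpha_{ij}$, so they fix $v(\alpha_{ij})$. As $\kappa(G)$ normalizes the action of $\g$, they preserve $U$. Hence so does $G$. Next, $\kappa(\alpha_{ij})=\omega(\alpha_{ij})$ fixes $v(\alpha_{ij})$ and commutes with $\g$, so it is the identity on $U$. The result follows, since the $\alpha_{ij}$ normally generate $\IA_n$ in $G$.
\end{proof}

It remains to show that $U=M_+$. Let $\Gamma_0=\{\gamma\in\Gamma\mid v(\gamma)\in U\}$, which is normal in $G$ by Lemma \ref{U}, and put $\overline G=G/\Gamma_0$. By construction, every $\alpha_{ij}$ has finite order in $\overline G$. Consider the subgroups
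\[
\Sigma_{ij}=\{g\in G\mid g\text{ commutes in }\overline G\text{ with some positive power of }\rho_{ij}\}.
\]
If $\gamma\in\Gamma\cap\Sigma_{ij}$, then $\exp(kX_{ij})$ fixes the image of $v(\gamma)$ in $M_+/U$ for infinitely many $k$. Hence
\begin{equation}\label{eq:sigma}
X_{ij}\,v(\gamma)\in U\qquad\text{for all }\gamma\in\Gamma\cap\Sigma_{ij}.
\end{equation}
Our aim is to prove that $\Sigma_{ij}$ contains the generators of $\IA_n$.

\begin{lemma}\label{conj}
The group $\Sigma_{ij}$ contains $\rho_{i,w}$ for all $w\in F^{(i)}$, and it contains every partial conjugation $\alpha_{kl}$.
\end{lemma}

\begin{proof}
We may take $(i,j)=(1,2)$. By (R1) we have $\rho_{12}^N=\lambda_{12}^{-N}\alpha_{12}^N$, and so $\rho_{12}^N=\lambda_{12}^{-N}$ in $\overline G$. Thus $\Sigma_{12}$ contains the centralizers of both $\rho_{12}$ and $\lambda_{12}$. In particular it contains all the $\lambda_{1,w}$ and $\rho_{1,w}$, and therefore all the $\alpha_{1l}$. There are four remaining cases.
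\begin{itemize}
\item If $k\ge3$ and $l\ne1$, then $\alpha_{kl}$ commutes with $\rho_{12}$.
\item If $l\ge3$, then (R2) gives $\alpha_{2l}\rho_{12}\alpha_{2l}^{-1}=\rho_{1l}^{-1}\rho_{12}\rho_{1l}$. Hence $\rho_{1l}\alpha_{2l}$ commutes with $\rho_{12}$, and $\alpha_{2l}\in\Sigma_{12}$.
\item If $k\ge3$, then (R2) gives $\rho_{12}^N\alpha_{k1}\rho_{12}^{-N}=\alpha_{k1}\alpha_{k2}^N$, which equals $\alpha_{k1}$ in $\overline G$.
\item By Lemma \ref{lanterns} i) and (\ref{eq:lantern}), we have $\lambda_{12}^{-N}\alpha_{21}\lambda_{12}^{N}=\alpha_{21}\alpha_{12}^N$, which equals $\alpha_{21}$ in $\overline G$.\qedhere
\end{itemize}
\end{proof}

Let $R_i$ be the image in $\overline G$ of the group $\{\rho_{i,w}\mid w\in F^{(i)}\}$.

\begin{lemma}\label{schur}
The commutator subgroup of $R_i$ is finite. Moreover, there is $m\ge1$ such that, for every $i$, the map $z\mapsto z^m$ is a homomorphism from $R_i$ to its center.
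\end{lemma}

\begin{proof}
Let $w\in F^{(i)}$ be such that $\alpha_{i,w}\in\Gamma$; these $w$ form a subgroup of finite index in $F^{(i)}$. By Lemma \ref{conj}, $\alpha_{i,w}$ lies in every $\Sigma_{kl}$. So (\ref{eq:sigma}) shows that $v(\alpha_{i,w})$ is $\g$-invariant modulo $U$, and hence belongs to $U$. In other words, $\alpha_{i,w}$ is trivial in $\overline G$. Then $\rho_{i,w}=\lambda_{i,w}^{-1}$ in $\overline G$, and this element is central in $R_i$ by (R1).

Thus the center of $R_i$ has finite index, say $m_i$. By Schur's theorem, $[R_i,R_i]$ is finite and $z\mapsto z^{m_i}$ is a homomorphism to the center, namely the transfer. We take $m=m_1\cdots m_n$.
\end{proof}

\begin{lemma}\label{comm}
The group $\Sigma_{ij}$ contains every $\mu_{kll'}$.
\end{lemma}

\begin{proof}
Write $\mu=\mu_{kll'}=\rho_{k,c}$, where $c=[a_l,a_{l'}]$. If $k=i$, the result is part of Lemma \ref{conj}. We distinguish three further cases.

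Suppose first that $k\notin\{i,j\}$. By (R2), $\rho_{ij}$ normalizes $R_k$, and hence also the finite group $[R_k,R_k]$. So a positive power of $\rho_{ij}$ centralizes this finite group, which contains the image of $\mu$.

Suppose next that $k=j$ and $i\notin\{l,l'\}$. By (R2), $\mu\rho_{ij}\mu^{-1}=\rho_{ij}\rho_{i,c}$. Since $c$ is a commutator, Lemma \ref{schur} gives $\mu\rho_{ij}^m\mu^{-1}=\rho_{ij}^m$ in $\overline G$.

Finally, suppose that $k=j$ and $i\in\{l,l'\}$. As $n\ge4$, we can choose an index $s\notin\{j,l,l'\}$. Then $\mu\in\Sigma_{is}$ by the first case, and $\mu\in\Sigma_{sj}$ by the second. Let $q$ be a positive multiple of $m$ such that $\mu$ commutes in $\overline G$ with $\rho_{is}^q$ and $\rho_{sj}^q$. By (R2) and Lemma \ref{schur}, in $\overline G$ we have
\[
\rho_{sj}^{q}\,\rho_{is}^{q}\,\rho_{sj}^{-q}=(\rho_{is}\rho_{ij}^{q})^{q}=\rho_{is}^{q}\,\rho_{ij}^{q^2}.
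\]
Therefore $\mu$ commutes with $\rho_{ij}^{q^2}$ in $\overline G$, as desired.
\end{proof}

\begin{proof}[Proof of Proposition \ref{main}]
By Theorem \ref{magnus} and Lemmas \ref{conj} and \ref{comm}, we have $\IA_n<\Sigma_{ij}$ for all $i\ne j$. Since $v(\Gamma)$ spans $M_+$ and the $X_{ij}$ generate $\g$, it follows from (\ref{eq:sigma}) that $M_+=\g M_+\subset U$. Now Lemma \ref{U} gives the result.
\end{proof}

The summand $M_0$ is dealt with by the results quoted in section \ref{s:defs}.

\begin{lemma}\label{M0}
We have $M_0=0$. Moreover, the space of coinvariants $M_A$ vanishes for every finite-index subgroup $A<G$.
\end{lemma}

\begin{proof}
Let $A$ be a finite-index subgroup of $\ker\omega$. It acts on $M$ through a Zariski dense subgroup of $\SL_n$, and so $M_A\cong M_0$. It therefore suffices to prove that $M_A=0$ for $A=\ker\omega$. This group contains $\Gamma$, and the five-term exact sequence includes
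\[
H_2(A/\Gamma,\Q)\longrightarrow M_A\longrightarrow H_1(A,\Q).
\]
The last term vanishes by Theorem \ref{T}. The surjection $A/\Gamma\to p(A)$ has finite kernel, so the first term is isomorphic to $H_2(p(A),\Q)$, which vanishes by Theorem \ref{borel}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thma}]
Suppose first that $\Gamma$ is normal in $G$. By Proposition \ref{main} and Lemma \ref{M0}, the finite group $\IA_n/\Gamma$ acts trivially on $H_1(\Gamma,\Q)$. By transfer, the coinvariants of this action map isomorphically to $H_1(\IA_n,\Q)$, and the theorem holds for $\Gamma$.

In general, choose a finite-index subgroup $\Gamma_1<\Gamma$ which is normal in $G$. The two maps $H_1(\Gamma_1,\Q)\to H_1(\Gamma,\Q)\to H_1(\IA_n,\Q)$ are surjective, and their composition is an isomorphism. Hence both are isomorphisms.
\end{proof}

\section{Solvable quotients}\label{s:solv}

In this section we prove Theorem \ref{thmb}, which we restate here.

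\begin{named}{Theorem \ref{thmb}}
Let $n\ge4$, and let $\Gamma<\IA_n$ be a subgroup of finite index. Then every virtually solvable quotient of $\Gamma$ is finite-by-nilpotent.
\end{named}

We will use two more results from the literature. The second is due to Groves \cite{Groves}; see Breuillard \cite{Breuillard} for this formulation.

\begin{theorem}[{\cite[Theorem 1.1]{EH}}]\label{EHfg}
For $n\ge4$, the group $[\IA_n,\IA_n]$ is finitely generated.
\end{theorem}

\begin{theorem}[\cite{Groves,Breuillard}]\label{groves}
Let $S$ be a finitely generated virtually solvable group which is not virtually nilpotent. Then some finite-index subgroup of $S$ has a metabelian quotient which is not virtually nilpotent.
\end{theorem}

We first consider nilpotent and abelian targets.

\begin{lemma}\label{malcev}
Let $\Gamma<\IA_n$ have finite index. The inclusion induces an isomorphism of Malcev completions. Consequently, every homomorphism from $\Gamma$ to a uniquely divisible nilpotent group extends uniquely to $\IA_n$.
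\end{lemma}

\begin{proof}
The inclusion is an isomorphism on $H_1(-,\Q)$ by Theorem \ref{thma}, and it is surjective on $H_2(-,\Q)$ by transfer. By the rational form of Stallings' theorem \cite{Stallings}, it induces an isomorphism between the Malcev completions of $\Gamma/\gamma_k\Gamma$ and $\IA_n/\gamma_k\IA_n$, for every $k$.
\end{proof}

\begin{lemma}\label{characters}
Let $\Gamma<\IA_n$ have finite index and be normal in $G$. If a homomorphism $\chi:\Gamma\to\C^*$ is invariant under conjugation by a finite-index subgroup $A<G$, then $\chi$ has finite image.
\end{lemma}

\begin{proof}
The map $\chi$ factors through the finitely generated abelian group $H_1(\Gamma,\Z)_A$, which is finite by Lemma \ref{M0}.
\end{proof}

The use of $G$ to permute a finite set of characters, in the next proof, follows Dimca--Papadima \cite{DP} and Dimca--Hain--Papadima \cite{DHP}. We write $\Gamma'=[\Gamma,\Gamma]$ and $\Gamma''=[\Gamma',\Gamma']$.

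\begin{proposition}\label{metabelian}
Let $\Gamma<\IA_n$ have finite index. Then $\Gamma'$ is finitely generated, and every metabelian quotient of $\Gamma$ is virtually nilpotent.
\end{proposition}

\begin{proof}
By Theorem \ref{thma}, the group $\Gamma\cap[\IA_n,\IA_n]$ maps trivially to $H_1(\Gamma,\Q)$. Its image in $\Gamma/\Gamma'$ is therefore finite. So $\Gamma'$ has finite index in $[\IA_n,\IA_n]$, and it is finitely generated by Theorem \ref{EHfg}.

For the second assertion we may pass to a subgroup of finite index, and assume that $\Gamma$ is normal in $G$. Then $G$ acts on the finitely generated abelian group $B=\Gamma'/\Gamma''$, and $\Gamma$ acts through the abelian group $\Gamma/\Gamma'$. The composition factors of the $\Gamma$-module $B\otimes\C$ are thus given by finitely many characters of $\Gamma$, and these are permuted by $G$. By Lemma \ref{characters}, each of them has finite image.

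Let $\Gamma_1<\Gamma$ be the finite-index subgroup of those elements that lie in the kernels of all these characters, and act trivially on the torsion subgroup of $B$. It contains $\Gamma'$ and acts nilpotently on $B$. As $\Gamma_1/\Gamma'$ is abelian, $\Gamma_1/\Gamma''$ is nilpotent.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmb}]
Let $\pi:\Gamma\to S$ be a surjection onto a virtually solvable group. Every finite-index subgroup of $S$ is a quotient of a finite-index subgroup of $\IA_n$. So Proposition \ref{metabelian} and Theorem \ref{groves} imply that $S$ is virtually nilpotent.

Choose a torsion-free nilpotent subgroup $S_1<S$ of finite index, and let $\Gamma_1=\pi^{-1}(S_1)$. The group $S_1$ embeds in its Malcev completion $S_1^\Q$. By Lemma \ref{malcev}, the map $\pi|_{\Gamma_1}$ extends to a homomorphism $\varphi:\Gamma\to S_1^\Q$. Since $\ker\varphi\cap\Gamma_1=\ker\pi$, the group $\ker\varphi/\ker\pi$ is a finite normal subgroup of $S$. The corresponding quotient is $\varphi(\Gamma)$, which is nilpotent.
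\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Suppose $K$ contains the $d$-th derived subgroup $\Gamma^{(d)}$ of a finite-index subgroup $\Gamma<\IA_n$, which we may assume to be normal. By Theorem \ref{thmb}, the finitely generated group $\IA_n/\Gamma^{(d+1)}$ is finite-by-nilpotent, and so all its subgroups are finitely generated. As $\Gamma^{(d+1)}<[K,K]$, the abelianization of $K$ is a quotient of one of these subgroups. The last assertion holds because $\IA_n^{(k)}<\gamma_k\IA_n<\IA_n(k)$.
\end{proof}

We end with the application to linear representations announced in the introduction.

\begin{proposition}\label{reps}
Let $A<\Aut(F_n)$ have finite index, and let $\theta:A\to\GL(d,\C)$ be a representation such that $\theta(A\cap\IA_n)$ is virtually solvable. Then there is a finite-index subgroup $A_0<A$ such that $\theta|_{A_0}$ extends to a representation of $\IA_n\cdot A_0$ which is unipotent on $\IA_n$.
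\end{proposition}

\begin{proof}
We may assume that $A<G$. By the Lie--Kolchin theorem, $\theta$ is triangularizable on a finite-index subgroup $\Gamma<A\cap\IA_n$, which we take to be normal in $G$. The diagonal characters of $\theta|_\Gamma$ are permuted by $A$, so they have finite image by Lemma \ref{characters}. After shrinking $\Gamma$, the Zariski closure $\mathbf U$ of $\theta(\Gamma)$ is unipotent, and it is normalized by $\theta(A)$.

Let $\mathbf N$ be the normalizer of $\mathbf U$ in $\GL(d,\C)$. The image of $A$ in the linear group $\mathbf N/\mathbf U$ is residually finite, and the image of $A\cap\IA_n$ is finite. Hence there is a finite-index subgroup $A_0<A$ with $\theta(A_0\cap\IA_n)<\mathbf U$. By Lemma \ref{malcev}, the restriction of $\theta$ to $A_0\cap\IA_n$ has a unique extension $\tilde\theta:\IA_n\to\mathbf U$. Uniqueness implies that $\tilde\theta(axa^{-1})=\theta(a)\tilde\theta(x)\theta(a)^{-1}$ for all $a\in A_0$ and $x\in\IA_n$. Therefore $xa\mapsto\tilde\theta(x)\theta(a)$ is a well-defined representation of $\IA_n\cdot A_0$.
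\end{proof}

\end{document}
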